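\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Ent}{Ent}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Poisson Statistics and Entropy]{Poisson Statistics for Ergodic Operators\\ of Finite Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an ergodic Schr\"odinger operator on $\bbZ^d$ whose potential has finite differential
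entropy per site, we prove that localization implies absolute continuity of the density of
states and Poisson statistics of the eigenvalues. We assume no independence, no mixing, and no
Wegner or Minami estimate. In one dimension the result applies wherever the Lyapunov exponent
is positive. For Jacobi matrices whose parameters have finite joint entropy per site, it
applies to the whole spectrum.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Following Molchanov \cite{Mol} and Minami \cite{Min}, one expects the eigenvalues of a random
operator to look locally like a Poisson process at energies where the eigenfunctions are
localized. We study this question for the operator
\begin{equation} \label{1.1}
(H\psi)(s)=\sum_{\abs{t-s}=1} a_{st}\psi(t)+b_s\psi(s)
\end{equation}
on $\ell^2(\bbZ^d)$. Throughout, $(a,b)$ is a real stationary ergodic random field with
\begin{equation} \label{1.2}
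0\le a_{st}=a_{ts}\le 1 \qquad \bbE\, b_0^2<\infty
\end{equation}
The case $a\equiv1$ is the Schr\"odinger operator with potential $b$.

We write $\Lambda=\Lambda_m=[-m,m]^d\cap\bbZ^d$ and $n=\abs{\Lambda}$. The restriction $H_\Lambda$
has eigenvalues $x_1\le\dots\le x_n$. Almost surely, $n^{-1}\sum_j\delta_{x_j}$ converges weakly to
the density of states measure $N(A)=\bbE\langle\delta_0,1_A(H)\delta_0\rangle$. For this and other
basic facts on ergodic operators, see \cite{AW,CL}. We say $H$ is \emph{localized} on a Borel
set $\calO\subset\bbR$ if, almost surely, the range of $1_\calO(H)$ has an orthonormal basis of
eigenvectors, each of which obeys
\begin{equation} \label{1.3}
\sum_s\abs{s}^{4d}\abs{\psi(s)}^2<\infty
\end{equation}
No uniformity is required in \eqref{1.3}.

The standard route from localization to Poisson statistics cuts $\Lambda$ into smaller cubes. It
needs distant cubes to be independent, or nearly so, and it needs the estimates of Wegner and
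Minami on the chance that one or two eigenvalues fall in a short interval. These are the
hypotheses of the general theory of Germinet--Klopp \cite{GK}, and of Klopp's proof
\cite{Klo13} of Minami's conjecture that a single realization has Poisson statistics at a
randomly chosen energy. For correlated potentials they are hard to verify, and often the
independence is simply absent. Even for the alloy-type potential
\begin{equation} \label{1.4}
b_s=\lambda\sum_t u(s-t)\,\omega_t \qquad \omega_t\text{ i.i.d.}
\end{equation}
the theorems of Tautenhahn--Veseli\'c \cite{TV} and Klopp \cite{Klo12} require that the Fourier
transform $\hat u$ have no zeros. Substitutes for Minami's argument were found by Klopp
\cite{Klo14}, Dietlein--Elgart \cite{DiE}, and Han \cite{Han}, all for potentials that are
independent at large distances. To our knowledge, it has remained open what kind of randomness
makes a general ergodic potential have Poisson statistics.

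We will show that one number suffices. Let $h_\Lambda$ be the differential entropy of
$(b_s)_{s\in\Lambda}$ given the $a_{st}$ with $s,t\in\Lambda$. That is, $h_\Lambda=-\bbE\log p$ if
there is a conditional density $p$, and $h_\Lambda=-\infty$ if there is none. We say $b$ has
\emph{finite entropy} if
\begin{equation} \label{1.5}
h\equiv\inf_m \frac{h_{\Lambda_m}}{\abs{\Lambda_m}}>-\infty
\end{equation}
For Schr\"odinger operators there is no conditioning, and $h$ is the usual entropy rate.
Condition \eqref{1.5} then holds for a Gaussian field whose spectral density has an integrable
logarithm. It holds for \eqref{1.4} if $\omega_0$ has a bounded density and $\log\abs{\hat u}$ is
integrable. It survives the addition of any independent stationary field, so it implies no
mixing at all.

By a \emph{test function} we mean a Borel function $\chi\colon\bbR\to[0,1]$ which is $1$ outside a
compact set. Put
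\begin{equation} \label{1.6}
\kappa=\int(1-\chi(t))\,dt \qquad \Phi_m(E)=\prod_{j=1}^n\chi\bigl(n(x_j-E)\bigr)
\end{equation}
For a Poisson process of intensity $\nu$, the product of $\chi$ over the points has mean
$e^{-\kappa\nu}$, and this characterizes the process.

Our main result (Theorem~\ref{T5.1}) is as follows. \emph{If $b$ has finite entropy and $H$ is
localized on $\calO$, then the restriction of $N$ to $\calO$ has a density $\nu$, and almost surely}
\begin{equation} \label{1.7}
\lim_{m\to\infty}\int_B g_m(E)\bigl[\Phi_m(E)-e^{-\kappa\nu(E)}\bigr]\,dE=0
\end{equation}
Here $\chi$ is any test function, $B$ is any bounded Borel subset of $\calO$, and the $g_m$ are any
nonrandom Borel functions with $\abs{g_m}\le1$.

With $g_m$ independent of $m$, \eqref{1.7} is the almost sure Poisson property considered in
\cite{Klo13}. It gives the law of the level spacings: for each compact interval $I\subset\calO$,
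almost surely,
\begin{equation} \label{1.8}
\frac1n\,\#\{j\mid x_j\in I,\ n(x_{j+1}-x_j)>\tau\}\to\int_I\nu(E)\,e^{-\tau\nu(E)}\,dE
\qquad\text{for all }\tau>0
\end{equation}
Letting $g_m$ vary gives
\begin{equation} \label{1.9}
\int_B\bigl|\bbE\,\Phi_m(E)-e^{-\kappa\nu(E)}\bigr|\,dE\to0
\end{equation}
This is Minami's fixed energy limit, with convergence in measure in $E$. We do not prove
convergence at each individual $E$. Nor do we treat potentials with discrete distribution,
such as those of \cite{Han}, for which $h=-\infty$.

The proof has two steps. In Sections~\ref{s2} and \ref{s3}, we show that the values of any
real ergodic field of finite entropy have Poisson statistics. In Section~\ref{s4}, we attach
each eigenvalue of $H$ to the site where its eigenfunction is largest, and we use eigenvalues
as coordinates in place of the $b_s$ at these sites. This change of variables loses only a
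bounded amount of entropy per site, so the eigenvalues themselves form fields of finite
entropy. The same estimate shows that \eqref{1.5} alone makes all eigenvalues of $H$ simple.
Section~\ref{s5} combines the two steps.

Sections~\ref{s6}--\ref{s8} contain three applications. In Section~\ref{s6}, we check that for
$d=1$ one can take $\calO$ to be the set where the Lyapunov exponent is positive. In
Section~\ref{s7}, we consider Jacobi matrices for which $a$ and $b$ jointly have finite entropy.
The Jacobian of the map from Jacobi parameters to spectral data then shows that one can take
$\calO=\bbR$, so Poisson statistics follows from entropy with no spectral hypothesis.
Section~\ref{s8} treats Gaussian and alloy-type potentials, including $u$ of mean zero.
Finally, Section~\ref{s9} shows that no weaker lower bound on $h_\Lambda$ can replace \eqref{1.5}
in the main result.

\section{Entropy and Resampling} \label{s2}

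In this section, we show that large deviation bounds for independent uniform variables carry
over, in a weak form, to any field of finite entropy. We write $\Ent$ for Shannon entropy and
$D(\bbP\,|\,\bbQ)$ for relative entropy. For $F\ge0$ and any event $G$, one has the standard
inequalities
\begin{gather}
\int\log F\,d\bbP\le D(\bbP\,|\,\bbQ)+\log\int F\,d\bbQ \label{2.1}\\
\bbP(G)\log\frac1{\bbQ(G)}\le D(\bbP\,|\,\bbQ)+\log2 \label{2.2}
\end{gather}
The second is the first with $F=1+1_G/\bbQ(G)$.

The letter $w$ always denotes one of $1,\frac12,\frac14,\dots$. The \emph{$w$-cells} are the
intervals $[kw,(k+1)w)$, and $[x]_w$ is the left endpoint of the cell containing $x$. Let
$a_\Lambda,b_\Lambda$ be the entries of $H_\Lambda$, and let $\bbP_\Lambda$ be their joint law. Define
$\bbQ^w_\Lambda$ by \emph{resampling}: draw $(a_\Lambda,b_\Lambda)$ from $\bbP_\Lambda$, and then move
each $b_s$, independently, to a uniform point of its $w$-cell. Put
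\begin{equation} \label{2.3}
F_\Lambda(w)=\Ent([b_\Lambda]_w\mid a_\Lambda)+\abs{\Lambda}\log w
\end{equation}
This is finite by \eqref{1.2}.

For $w'<w$, the difference $F_\Lambda(w)-F_\Lambda(w')$ is the relative entropy of $\bbP_\Lambda$
with respect to $\bbQ^w_\Lambda$ on the $\sigma$-algebra generated by $a_\Lambda$ and
$[b_\Lambda]_{w'}$. These $\sigma$-algebras increase to the full one, so
\begin{equation} \label{2.4}
F_\Lambda(w)\downarrow h_\Lambda\ \text{ as }w\downarrow0 \qquad\qquad
D(\bbP_\Lambda\,|\,\bbQ^w_\Lambda)=F_\Lambda(w)-h_\Lambda
\end{equation}

\begin{lemma} \label{L2.1}
The limit $f(w)=\lim_m F_{\Lambda_m}(w)/\abs{\Lambda_m}$ exists and decreases to $h$ as
$w\downarrow0$. Thus, under \eqref{1.5},
\begin{equation} \label{2.5}
e(w)\equiv\limsup_{m\to\infty}\frac{D(\bbP_{\Lambda_m}\,|\,\bbQ^w_{\Lambda_m})}{\abs{\Lambda_m}}\to0
\qquad\text{as }w\downarrow0
\end{equation}
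\end{lemma}

\begin{proof}
$F_\Lambda(w)$ is translation invariant and subadditive over disjoint sets. So the limit exists and
equals the infimum over $m$. Interchanging the infima over $m$ and $w$ gives $f(w)\downarrow h$.
By \eqref{2.4}, $e(w)\le f(w)-h$.
\end{proof}

\begin{proposition} \label{P2.2}
Assume \eqref{1.5}, and fix $w$ and $c>0$. Let $A_m$ be events determined by
$(a_{\Lambda_m},b_{\Lambda_m})$. Suppose that, for all large $m$ and for every value of $a$ and of
the $w$-cells, $A_m$ has probability at most $e^{-c\abs{\Lambda_m}}$ when the $b_s$ are independent
and uniform in their cells. Then
\begin{equation} \label{2.6}
\bbP(A_m\text{ occurs for infinitely many }m)\le\frac{2^{d+2}\,e(w)}{c}
\end{equation}
\end{proposition}

\begin{remarks}
1. In both of our applications, $c$ will not depend on $w$, so the right side of \eqref{2.6} can
be made as small as we like.

\smallskip
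2. The proof is a packing and counting argument of the kind used by Ornstein--Weiss \cite{OW}.
\end{remarks}

\begin{proof}
Call the left side $\alpha$, suppose $\alpha>0$, and put $\beta=2^{-d-1}\alpha$. Given a large $M$,
pick $M'$ so that $\bigcup_{M\le m\le M'}A_m$ has probability greater than $\alpha/2$. For
$M\le m\le M'$, call the cube $s+\Lambda_m$ \emph{marked} if the field translated by $s$ lies in
$A_m$.

Let $\Lambda$ be a much larger cube. By the ergodic theorem, with probability tending to $1$, at
least $\alpha\abs{\Lambda}/2$ sites are centers of marked cubes contained in $\Lambda$. Select disjoint
ones greedily, the largest first. Every center then lies in $s+\Lambda_{2m}$ for some selected
cube $s+\Lambda_m$. So $\bbP(G)\to1$, where $G$ is the event that $\Lambda$ contains disjoint marked
cubes of total volume at least $\beta\abs{\Lambda}$.

Under $\bbQ^w_\Lambda$, disjoint cubes are independent given $a$ and the cells. So the probability
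that a given disjoint family of this volume consists of marked cubes is at most
$e^{-c\beta\abs{\Lambda}}$. A family has at most $k=\abs{\Lambda}/\abs{\Lambda_M}$ members. It is determined by
its set of centers and its list of radii, which are positive integers with sum at most
$\abs{\Lambda}$. Each of these two can be chosen in at most $\sum_{j\le k}\binom{\abs{\Lambda}}{j}$ ways.
If $M$ is large enough, there are therefore at most $e^{c\beta\abs{\Lambda}/2}$ families, and
$\bbQ^w_\Lambda(G)\le e^{-c\beta\abs{\Lambda}/2}$. Now \eqref{2.2} gives $c\beta/2\le e(w)$, which is
\eqref{2.6}.
\end{proof}

\section{Poisson Statistics for Stationary Fields} \label{s3}

We next prove \eqref{1.7} when there is no hopping. For a finite list $X$ of real numbers, set
\begin{equation} \label{3.1}
\Phi(X;E)=\prod_{x\in X}\chi\bigl(n(x-E)\bigr)
\end{equation}
where still $n=\abs{\Lambda_m}$. Since the factors lie in $[0,1]$, we have two facts.
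\begin{itemize}
\item[(a)] Adding or removing one point changes $\Phi(X;\cdot)$ by at most $\kappa/n$ in $L^1(\bbR)$.
\item[(b)] Moving one point by $t/n$ changes it by at most
$n^{-1}\|\chi(\cdot+t)-\chi\|_1$ in $L^1(\bbR)$, and $\|\chi(\cdot+t)-\chi\|_1\to0$ as $t\to0$.
\end{itemize}

\begin{theorem} \label{T3.1}
Let $(y_s)_{s\in\bbZ^d}$ be a real stationary ergodic field with $\bbE\,y_0^2<\infty$ and finite
entropy \textup{(}with no conditioning\textup{)}. Then $y_0$ has a density $\nu$. For any test
function $\chi$, bounded Borel set $B$, and nonrandom $g_m$ with $\abs{g_m}\le1$, almost surely
\begin{equation} \label{3.2}
\int_B g_m(E)\bigl[\Phi(y_{\Lambda_m};E)-e^{-\kappa\nu(E)}\bigr]\,dE\to0
\end{equation}
\end{theorem}

\begin{remark}
Concentration inequalities are used in a similar way to prove Poisson genericity of independent
and of exponentially mixing sequences of digits; see \cite{ABC}.
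\end{remark}

\begin{proof}
The density exists because the entropy of the single site $\Lambda_0$ is finite. We can suppose
$\kappa>0$. Let $Z_m=\int_Bg_m\Phi(y_\Lambda;E)\,dE$. Fix $w$, and let $\bar Z_m$ be the mean of $Z_m$
under resampling, given the $w$-cells of the $y_s$.

By (a), changing one $y_s$ changes $Z_m$ by at most $2\kappa/n$. So the bounded differences
inequality \cite{McD} shows that, given the cells, the event $\abs{Z_m-\bar Z_m}>\eps$ has
resampling probability at most $2\exp(-\eps^2n/2\kappa^2)$. Proposition~\ref{P2.2}, with
$c=\eps^2/4\kappa^2$, gives
\begin{equation} \label{3.3}
\bbP\Bigl(\limsup_m\abs{Z_m-\bar Z_m}>\eps\Bigr)\le 2^{d+4}\kappa^2\eps^{-2}\,e(w)
\end{equation}

To compute $\bar Z_m$, let $J$ be a $w$-cell and let $n_J$ be the number of $s\in\Lambda$ with
$y_s\in J$. If $E$ is interior to $J$ and $n$ is large, the resampling mean of $\Phi(y_\Lambda;E)$ is
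\[
\Bigl(1-\frac{\kappa}{nw}\Bigr)^{n_J}
\]
By the ergodic theorem, this converges almost surely to $e^{-\kappa\nu_w(E)}$, where $\nu_w(E)$ is the
average of $\nu$ over $J$. By bounded convergence,
\begin{equation} \label{3.4}
\limsup_m\Bigl|\bar Z_m-\int_Bg_me^{-\kappa\nu}\,dE\Bigr|\le\kappa\|\nu_w-\nu\|_1
\end{equation}
The right sides of \eqref{3.3} and \eqref{3.4} tend to zero with $w$. Since $\eps$ is arbitrary,
\eqref{3.2} follows.
\end{proof}

\section{The Entropy of the Eigenvalues} \label{s4}

In this section, we pass from the entropy of $b$ to the entropy of the eigenvalues of $H$. We
assume \eqref{1.5}, and we put
\begin{equation} \label{4.1}
D_0=-h+\tfrac12\log2\pi+\tfrac12\,\bbE\,b_0^2
\end{equation}
Let $\bbQ_\Lambda$ be the product of the law of $a_\Lambda$ and standard Gaussian measure on
$\bbR^\Lambda$. Then $D(\bbP_\Lambda\,|\,\bbQ_\Lambda)\le D_0\abs{\Lambda}$. Events defined below by the
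existence of eigenvectors are projections of Borel sets, so they are measurable once $\bbP$ is
completed.

\begin{lemma} \label{L4.1}
Fix $w$ and $0<\theta\le1$. Let $Z=(T,(y_s)_{s\in T})$, with $T\subset\Lambda$ and $y_s\in\bbR$, be a
random variable taking finitely many values. Suppose that almost surely there are real vectors
$\varphi_s\in\ell^2(\Lambda)$, $s\in T$, with $\|\varphi_s\|\le1$ and
\begin{equation} \label{4.2}
\|(H_\Lambda-y_s)\varphi_s\|\le2w \qquad \varphi_s(s)^2\ge\theta \qquad
\sum_{t\in T\setminus\{s\}}\varphi_s(t)^2\le\frac\theta2
\end{equation}
Then
\begin{equation} \label{4.3}
\Ent(Z)\ge\bbE\abs{T}\,\log\frac{\theta}{8w}-D_0\abs{\Lambda}
\end{equation}
\end{lemma}

\begin{proof}
For a value $z=(T,y)$ of $Z$, let $B_z$ be the closed set of $(a_\Lambda,b_\Lambda)$ for which such
vectors exist. Take two points of $B_z$ with the same $a_\Lambda$, whose diagonals $b$ and $b'$ agree
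off $T$. With the obvious notation, for each $s\in T$,
\begin{equation} \label{4.4}
\sum_{t\in T}(b_t-b'_t)\,\varphi_s(t)\varphi'_s(t)
=\langle(H_\Lambda-y_s)\varphi_s,\varphi'_s\rangle-\langle\varphi_s,(H'_\Lambda-y_s)\varphi'_s\rangle
\end{equation}
The right side has absolute value at most $4w$. Choose $s$ to maximize $\abs{b_s-b'_s}$. By
\eqref{4.2} and the Schwarz inequality, the left side has absolute value at least
$\frac\theta2\abs{b_s-b'_s}$. Thus, once $a_\Lambda$ and $b_{\Lambda\setminus T}$ are fixed, $b_T$ is
confined to a cube of side $8w/\theta$. The Gaussian density is less than $1$, so
\begin{equation} \label{4.5}
\bbQ_\Lambda(B_z)\le(8w/\theta)^{\abs{T}}
\end{equation}

It follows that $F=\sum_z\bbP(Z=z)\,(\theta/8w)^{\abs{T}}\,1_{B_z}$ has $\int F\,d\bbQ_\Lambda\le1$.
Keeping only the term $z=Z$, we get
\[
\bbE\log F\ge-\Ent(Z)+\bbE\abs{T}\log(\theta/8w)
\]
and \eqref{2.1} gives \eqref{4.3}.
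\end{proof}

We will take the $\varphi_s$ to be restrictions of eigenvectors of $H$. For $\psi$ in the domain of
$H$ and $E$ real, \eqref{1.2} gives
\begin{equation} \label{4.6}
\|(H_\Lambda-E)1_\Lambda\psi\|\le\|(H-E)\psi\|+2d\,\|1_{\Lambda^c}\psi\|
\end{equation}

\begin{theorem} \label{T4.2}
If \eqref{1.5} holds, then almost surely every eigenvalue of $H$ is simple.
\end{theorem}

\begin{remark}
For independent potentials with a density, this is due to Simon \cite{Sim94}; see also
Klein--Molchanov \cite{KM}.
\end{remark}

\begin{proof}
If $E$ is a multiple eigenvalue, there are two sites and two real eigenvectors for $E$, each
nonzero at one of the sites and zero at the other. So if the theorem fails, then by
stationarity there are $\theta>0$, an integer $R$, and $t\in\Lambda_R\setminus\{0\}$ for which the
following event has probability $p>0$: some $E\in[-R,R]$ has real unit eigenvectors $\psi,\psi'$
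with
\begin{gather*}
\psi(0)^2\ge\theta \qquad \psi'(t)^2\ge\theta \qquad \psi(t)=\psi'(0)=0\\
\|1_{\Lambda_R^c}\psi\|^2\le\theta/2 \qquad \|1_{\Lambda_R^c}\psi'\|^2\le\theta/2
\end{gather*}
Given $w$, we also require that $\psi$ and $\psi'$ have norm at most $w/2d$ outside $\Lambda_{R'}$. For
$R'\ge R$ large enough, the smaller event still has probability at least $p/2$.

Consider the sites $s\in(2R+1)\bbZ^d$ with $s+\Lambda_{R'}\subset\Lambda$ at which the translate of the
smaller event occurs, and let $k$ be their number. Then
$\bbE k\ge(p/2+o(1))\abs{\Lambda}/\abs{\Lambda_R}$. Let $T$ consist of the $2k$ sites $s$ and $s+t$, and
put $y_s=y_{s+t}=[E]_w$, taking the least value if there is a choice. The cubes $s+\Lambda_R$ are
disjoint, so by \eqref{4.6}, the restrictions of the eigenvectors to $\Lambda$ obey \eqref{4.2}. But
$Z$ is determined by a subset of $\Lambda$ and only $k$ numbers. Hence
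\[
2\,\bbE k\,\log\frac\theta{8w}-D_0\abs{\Lambda}\le\Ent(Z)
\le\abs{\Lambda}\log2+\bbE k\,\log\Bigl(\frac{2R}{w}+2\Bigr)
\]
Divide by $\abs{\Lambda}$ and let $m\to\infty$. For small $w$ this is a contradiction.
\end{proof}

For the rest of this section, suppose also that $H$ is localized on $\calO$. For an eigenvalue
$E\in\calO$, let $\psi_E$ be a real unit eigenvector. Its \emph{center}, $c(E)$, is the
lexicographically first site where $\abs{\psi_E}$ is maximal. For Borel $A\subset\calO$, stationarity
gives
\begin{equation} \label{4.7}
\begin{split}
N(A)&=\sum_s\bbE\sum_{E\in A,\ c(E)=s}\psi_E(0)^2
=\sum_s\bbE\sum_{E\in A,\ c(E)=0}\psi_E(-s)^2\\
&=\bbE\,\#\{E\in A\mid c(E)=0\}
\end{split}
\end{equation}

Fix $0<\theta\le1$ and $r\in\{1,\frac12,\frac14,\dots\}$. Call an eigenvalue $E\in\calO$
\emph{peaked} if $\psi_E(c(E))^2\ge\theta$. Call it \emph{selected} if it is peaked and
\begin{equation} \label{4.8}
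\sum_{E'}\psi_E(c(E'))^2\le\frac\theta2
\end{equation}
where $E'$ runs over the other peaked eigenvalues in the $r$-cell of $E$. Let $N_{\theta,r}(A)$ be
the expected number of selected $E\in A$ with $c(E)=0$. By \eqref{4.7}, $N_{\theta,r}\le N|_\calO$.

By Bessel's inequality, a site is the center of at most $1/\theta$ peaked eigenvalues. So the sum
in \eqref{4.8} is finite, and it decreases to $0$ as $r\downarrow0$. Thus every eigenvalue in $\calO$
is peaked for small $\theta$, and every peaked eigenvalue is selected for small $r$. By monotone
convergence,
\begin{equation} \label{4.9}
\lim_{\theta\downarrow0}\,\lim_{r\downarrow0}\,\bigl[N(\calO)-N_{\theta,r}(\bbR)\bigr]=0
\end{equation}

Let $I$ be an $r$-cell. By \eqref{4.8}, each site $s$ is the center of at most one selected
eigenvalue in $I$. Let $y_s^I$ be this eigenvalue if it exists. At the other sites, let the
$y_s^I$ be uniform on a fixed $1$-cell at positive distance from $I$, independent of each other
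and of $H$. The field $y^I$ is bounded. It is a factor of the product of an ergodic field and an
i.i.d.\ field, so it is stationary and ergodic.

\begin{proposition} \label{P4.3}
The field $y^I$ has finite entropy. Its entropy per site is at least $-D_0-\log(16/\theta)$.
\end{proposition}

\begin{proof}
Fix $w\le r$. Let $T_0$ be the set of sites of $\Lambda$ which are centers of selected eigenvalues
$E\in I$. Let $T\subset T_0$ consist of those for which $\|1_{\Lambda^c}\psi_E\|\le w/2d$. The
probability that $s\in T_0\setminus T$ tends to zero as the distance from $s$ to $\Lambda^c$ tends to
infinity. Therefore $\bbE\abs{T_0\setminus T}=o(\abs{\Lambda})$.

Let $Z=(T,([y_s^I]_w)_{s\in T})$, and define $Z_0$ in the same way from $T_0$. By \eqref{4.6} and
\eqref{4.8}, Lemma~\ref{L4.1} applies to $Z$. Also, $\Ent(Z)\le\Ent(Z_0)+\abs{\Lambda}\log2$. Since the
$y_s^I$ with $s\notin T_0$ are independent and uniform,
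\begin{align*}
\Ent([y^I_\Lambda]_w)+\abs{\Lambda}\log w&=\Ent(Z_0)+\bbE\abs{T_0}\log w\\
&\ge-\abs{\Lambda}\bigl(D_0+\log(16/\theta)\bigr)+\bbE\abs{T_0\setminus T}\log w
\end{align*}
Divide by $\abs{\Lambda}$, let $m\to\infty$, and then let $w\downarrow0$, using Lemma~\ref{L2.1}.
\end{proof}

\section{Poisson Statistics for the Eigenvalues} \label{s5}

We can now prove the main result. What remains is to compare the eigenvalues of $H_\Lambda$ with
the eigenvalues of $H$ whose centers lie in $\Lambda$.

\begin{theorem} \label{T5.1}
Suppose that \eqref{1.2} and \eqref{1.5} hold and that $H$ is localized on the Borel set $\calO$.
Then the restriction of $N$ to $\calO$ is absolutely continuous. If $\nu$ is its density, then
\eqref{1.7}, \eqref{1.8}, and \eqref{1.9} hold.
\end{theorem}

\begin{proof}
On an $r$-cell $I$, the law of $y_0^I$ agrees with $N_{\theta,r}$. By Proposition~\ref{P4.3} and
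Theorem~\ref{T3.1}, $N_{\theta,r}$ has a density $\nu_{\theta,r}$. By \eqref{4.9}, $N|_\calO$ is a limit
in norm of these measures, so it has a density $\nu$.

By inner regularity of Lebesgue measure, it is enough to prove \eqref{1.7} for compact $B$. Let
$\eps>0$, and let $U$ be the union of the $r$-cells that meet $B$. Choose $\theta$ and then $r$ so
small that
\begin{equation} \label{5.1}
\|\nu-\nu_{\theta,r}\|_1\le\eps \qquad N(\overline U\setminus B)\le\eps
\end{equation}
Let $X$ be the set of selected eigenvalues in $U$ with center in $\Lambda$. If $I\subset U$ is an
$r$-cell and $E\in I$, then $\Phi(X;E)=\Phi(y^I_\Lambda;E)$ unless $E$ is within $O(1/n)$ of an endpoint
of $I$. So Theorem~\ref{T3.1}, applied to each of these finitely many cells, shows that almost
surely
\begin{equation} \label{5.2}
\limsup_m\Bigl|\int_Bg_m\bigl[\Phi(X;E)-e^{-\kappa\nu(E)}\bigr]\,dE\Bigr|\le\kappa\eps
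\end{equation}
By the ergodic theorem and \eqref{5.1},
\begin{equation} \label{5.3}
\abs{X}/n\to N_{\theta,r}(U)\ge N(\overline U)-2\eps
\end{equation}

By \eqref{1.3} and Theorem~\ref{T4.2}, $M_E=\sum_s\abs{s-c(E)}^{4d}\psi_E(s)^2$ is finite for each
eigenvalue $E\in\calO$. By \eqref{4.7}, we can pick $M$ so that the expected number of $E\in\calO$ with
$c(E)=0$ and $M_E>M$ is at most $\eps$. Let $X'$ be the set of $E\in X$ with $M_E\le M$ whose center
is at distance at least $m^{4/5}$ from $\Lambda^c$. Then, almost surely,
\begin{equation} \label{5.4}
\abs{X\setminus X'}\le(\eps+o(1))\,n
\end{equation}
and
\begin{equation} \label{5.5}
\delta^2\equiv\sum_{E\in X'}\|1_{\Lambda^c}\psi_E\|^2\le\frac n\theta\,M\,m^{-16d/5}=o(n^{-2})
\end{equation}

Take $k$ points of $X'$, and let $[E_0-\rho,E_0+\rho]$ be their convex hull. A unit vector $\psi$ in
the span of their eigenvectors has $\|1_{\Lambda^c}\psi\|\le\delta$. By \eqref{4.6},
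\[
\|(H_\Lambda-E_0)1_\Lambda\psi\|\le\rho+2d\delta \qquad \|1_\Lambda\psi\|\ge1-\delta
\]
So for large $m$, $H_\Lambda$ has at least $k$ eigenvalues within $\rho+C\delta$ of $E_0$, where $C$
depends only on $d$ and the diameter of $U$. Given any subset of $X'$, apply this in each
component of its closed $C\delta$-neighborhood. This verifies the condition of Hall's marriage
theorem. Hence there is an injection $E\mapsto j(E)$ on $X'$ with $\abs{x_{j(E)}-E}\le C\delta=o(1/n)$.

For large $m$, only the $x_j$ within $n^{-1/2}$ of $U$ affect $\Phi_m$ on $B$, and the matched $x_j$ are
among them. By weak convergence to $N$, there are at most $(N(\overline U)+o(1))n$ such $j$. By
\eqref{5.3} and \eqref{5.4}, at most $(3\eps+o(1))n$ of them are unmatched. Facts (a) and (b) of
Section~\ref{s3} now give
\[
\limsup_m\int_B\abs{\Phi_m(E)-\Phi(X;E)}\,dE\le4\kappa\eps
\]
Since $\eps$ is arbitrary, this and \eqref{5.2} prove \eqref{1.7}.

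To get \eqref{1.9}, let $g_m$ be the sign of $\bbE\,\Phi_m-e^{-\kappa\nu}$, and take expectations in
\eqref{1.7} using bounded convergence.

To get \eqref{1.8}, let $\ell_0,\ell_1,\dots$ be the lengths of the pieces into which the $x_j$ cut
$I$. For $\chi=1-1_{[0,\tau]}$,
\[
\int_I\Phi_m(E)\,dE=\frac1n\sum_i(n\ell_i-\tau)_++O(\tau/n)
\]
The sum is a convex function of $\tau$. By \eqref{1.7}, almost surely it converges, for all rational
$\tau>0$, to the differentiable function $\int_Ie^{-\tau\nu(E)}\,dE$. So its right derivative
converges at every $\tau>0$. Up to $O(1/n)$, that derivative is minus the left side of \eqref{1.8}.
\end{proof}

\section{Application 1: Positive Lyapunov Exponent} \label{s6}

This section and the next concern $d=1$, where we can verify the localization hypothesis. We
write $a_s=a_{s,s+1}$ and assume
\begin{equation} \label{6.1}
\bbE\log a_0>-\infty
\end{equation}
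For any finite $\Lambda\subset\bbZ$, let $P_\Lambda(z)=\det(z-H_\Lambda)$. Put
\begin{equation} \label{6.2}
\Gamma(z)=\int\log\abs{z-x}\,dN(x) \qquad L(z)=\Gamma(z)-\bbE\log a_0
\end{equation}
By the Thouless formula, $L$ is the Lyapunov exponent.

\begin{theorem} \label{T6.1}
Let $d=1$, and assume \eqref{1.2}, \eqref{1.5}, and \eqref{6.1}. Then $H$ is localized on
$\calO=\{E\mid L(E)>0\}$, so the conclusions of Theorem~\ref{T5.1} hold on this set.
\end{theorem}

\begin{remarks}
1. If $a\equiv1$ and $b$ is bounded, then $\calO$ has full Lebesgue measure. Indeed, \eqref{1.5}
prevents $b_0$ from being a function of the past, so Kotani's theorem \cite{Sim83} applies. We
do not know whether $\calO$ must also have full $N$-measure in this case.

\smallskip
2. For localization under other assumptions on correlated potentials, see \cite{Sim85,ADZ}.
The last part of our proof follows the scheme of Jitomirskaya--Zhu \cite{JZ} for independent
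potentials. Averaging of determinants, as in Lemma~\ref{L6.2}, is used in \cite{ETV}.
\end{remarks}

Consider intervals $\Lambda=[\alpha k+O(1),\beta k+O(1)]$ with $\alpha<\beta$ fixed integers and
$k\to\infty$. Almost surely, the normalized counting measure of the eigenvalues of $H_\Lambda$ converges
to $N$. This is standard if $\alpha$ or $\beta$ is $0$, and the general case follows because cutting
one bond is a perturbation of rank two. The second moments of these measures stay bounded, by
the ergodic theorem. Therefore
\begin{equation} \label{6.3}
\abs{\Lambda}^{-1}\log\abs{P_\Lambda(z)}\to\Gamma(z)\qquad\text{locally uniformly on }\bbC\setminus\bbR
\end{equation}
For real $E$, we have $\abs{P_\Lambda(E)}\le\abs{P_\Lambda(E+i\delta)}$, and
$\Gamma(E+i\delta)\downarrow\Gamma(E)$ as $\delta\downarrow0$. So, on the same event,
\begin{equation} \label{6.4}
\limsup\,\abs{\Lambda}^{-1}\log\abs{P_\Lambda(E)}\le\Gamma(E)\qquad\text{for all real }E
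\end{equation}
For a lower bound, we fix $0<\delta\le1$ and study the ratio
\begin{equation} \label{6.5}
R_\Lambda(E)=\biggl|\frac{P_\Lambda(E+i\delta)}{P_\Lambda(E)}\biggr|
=\prod_j\Bigl(1+\frac{\delta^2}{(E-x_j)^2}\Bigr)^{1/2}
\end{equation}

\begin{lemma} \label{L6.2}
Fix $a$, and let the $b_s$ be independent and uniform on intervals of length $w$. Then for real
$E$, the mean of $R_\Lambda(E)^{3/4}$ is at most $\exp\bigl(7(\delta/w)^{3/4}\abs{\Lambda}\bigr)$.
\end{lemma}

\begin{proof}
Expanding along the diagonal,
\[
P_\Lambda(E+i\delta)=\sum_{T\subset\Lambda}(i\delta)^{\abs{T}}P_{\Lambda\setminus T}(E)
\]
The mean of $\abs{b_s-c}^{-3/4}$ is at most $7w^{-3/4}$ for every $c$. Also, $P_\Lambda(E)$ is an affine
function of $b_s$ with slope $-P_{\Lambda\setminus\{s\}}(E)$, which is almost surely nonzero.
Integrating over the $b_s$ with $s\in T$, one at a time, shows that
$\abs{P_{\Lambda\setminus T}(E)/P_\Lambda(E)}^{3/4}$ has mean at most $(7w^{-3/4})^{\abs{T}}$. Since
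$t\mapsto t^{3/4}$ is subadditive, summing over $T$ gives the bound
$(1+7(\delta/w)^{3/4})^{\abs{\Lambda}}$.
\end{proof}

\begin{lemma} \label{L6.3}
If $R_\Lambda(E)\ge1/\rho$ and $\abs{E'-E}\le\rho$, then $R_\Lambda(E')\ge\delta/(3\abs{\Lambda}\rho)$.
\end{lemma}

\begin{proof}
Every factor in \eqref{6.5} is at least $1$. If $\abs{E-x_j}\le2\abs{\Lambda}\rho$ for some $j$, the $j$th
factor at $E'$ already gives the bound. Otherwise, passing from $E$ to $E'$ divides each factor by
at most $1+1/(2\abs{\Lambda})$, and so $R_\Lambda(E')\ge e^{-1/2}/\rho$.
\end{proof}

\begin{proposition} \label{P6.4}
Let $\eps>0$ and $K<\infty$. Almost surely, there is a $\delta\in(0,1]$ so that for all large $k$, all
$E\in[-K,K]$, and all $c\in\{\pm(2k+1),\pm(2k+2)\}$,
\begin{equation} \label{6.6}
\min\bigl(R_{\Lambda_k}(E),\,R_{c+\Lambda_k}(E)\bigr)<e^{\eps k}
\end{equation}
\end{proposition}

\begin{proof}
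Given $w$, choose $\delta$ so small that $42(\delta/w)^{3/4}\le\eps/8$. Suppose \eqref{6.6} fails for
some $E$ and $c$. By Lemma~\ref{L6.3} with $\rho=e^{-\eps k}$,
\[
\int_{-K-1}^{K+1}\bigl(R_{\Lambda_k}(E')\,R_{c+\Lambda_k}(E')\bigr)^{3/4}\,dE'
\ge\Bigl(\frac{\delta}{6k+3}\Bigr)^{3/2}e^{\eps k/2}
\]
The two intervals are disjoint, so they are independent under resampling once $a$ and the cells
are given. By Lemma~\ref{L6.2}, the left side then has mean at most $(2K+2)e^{\eps k/8}$. So for
large $k$, the resampling probability that \eqref{6.6} fails is at most $e^{-\eps k/3}$.

This failure is an event determined in $\Lambda_{3k+2}$, which has $6k+5$ sites. Proposition~\ref{P2.2}
applies with the constant $\eps/20$. So \eqref{6.6} fails for infinitely many $k$ with probability at
most $160\,e(w)/\eps$. Now let $w\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T6.1}]
We work on a translation invariant event of full probability on which \eqref{6.3}, \eqref{6.4},
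the ergodic theorem for $\log a_s$, and Proposition~\ref{P6.4} for all rational $\eps$ and $K$ hold.
By Shnol's theorem (see \cite{AW,CL}), the spectral measures of $H$ are carried by the $E$ for
which $H\psi=E\psi$ has a nonzero polynomially bounded solution. It suffices to show that any such
solution with $L(E)>0$ decays exponentially. After a translation, $\psi(0)\ne0$.

For $\Lambda=[c-k,c+k]$ with $P_\Lambda(E)\ne0$, Cramer's rule gives
\begin{equation} \label{6.7}
\begin{split}
P_\Lambda(E)\,\psi(c)&=a_c\cdots a_{c+k}\,P_{[c-k,c-1]}(E)\,\psi(c+k+1)\\
&\qquad+a_{c-k-1}\cdots a_{c-1}\,P_{[c+1,c+k]}(E)\,\psi(c-k-1)
\end{split}
\end{equation}
Choose rational $\eps<L(E)/8$ and $K\ge\abs{E}$, and take $\delta$ from Proposition~\ref{P6.4}. Let $k$
be large, and let $c$ be $0$, $\pm(2k+1)$, or $\pm(2k+2)$. If $R_\Lambda(E)<e^{\eps k}$, then \eqref{6.3}
and $\Gamma(E+i\delta)\ge\Gamma(E)$ give
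\[
\abs{P_\Lambda(E)}\ge e^{2k(\Gamma(E)-\eps)}
\]
On the right of \eqref{6.7}, each product of $a$'s is at most $e^{k(\bbE\log a_0+\eps)}$, and by
\eqref{6.4}, each determinant is at most $e^{k(\Gamma(E)+\eps)}$ in absolute value. Thus
\begin{equation} \label{6.8}
\abs{\psi(c)}\le e^{-kL(E)/2}\bigl(\abs{\psi(c+k+1)}+\abs{\psi(c-k-1)}\bigr)
\end{equation}

Since $\psi(0)\ne0$ and $\psi$ is polynomially bounded, \eqref{6.8} is false for $c=0$ and $k$ large.
Hence $R_{\Lambda_k}(E)\ge e^{\eps k}$ for all large $k$. By \eqref{6.6}, \eqref{6.8} then holds for
the other four values of $c$. These values exhaust all sites far from the origin, so $\psi$ decays
exponentially.
\end{proof}

\begin{remark}
If $b$ is replaced by $\lambda b$ with $\lambda$ large, then $\calO=\bbR$. To see this, integrate one
variable at a time as in Lemma~\ref{L6.2}. Under the Gaussian measure $\bbQ_\Lambda$ of
Section~\ref{s4}, $\abs{P_\Lambda(z)}^{-3/4}$ has mean at most $(C\lambda^{-3/4})^{\abs{\Lambda}}$. By
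\eqref{2.2}, there is a $K$, independent of $z$ and $\lambda$, so that
$\abs{P_\Lambda(z)}\ge(\lambda/K)^{\abs{\Lambda}}$ with $\bbP$-probability at least $\frac12$. By \eqref{6.3},
$\Gamma\ge\log(\lambda/K)$ off the real axis, and so also on it.
\end{remark}

\section{Application 2: Jacobi Matrices of Finite Joint Entropy} \label{s7}

If the $a$'s are random as well, no assumption on the Lyapunov exponent is needed. The reason is
that the change to spectral coordinates can then be made exactly. Let $J_n=H_{[1,n]}$ have
eigenvalues $x_1<\dots<x_n$, unit eigenvectors $\psi_j$, and weights $\rho_j=\psi_j(1)^2$. The map
$(a,b)\mapsto(x,\rho)$ is a bijection from $(0,\infty)^{n-1}\times\bbR^n$ onto the set of ordered $x$
and positive $\rho$ with $\sum_j\rho_j=1$. Moreover,
\begin{equation} \label{7.1}
\prod_{s=1}^{n-1}\frac{da_s}{a_s}\,\prod_{s=1}^n db_s
=2^{-(n-1)}\,dx_1\cdots dx_n\,\frac{d\rho_1\cdots d\rho_{n-1}}{\rho_1\cdots\rho_n}
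\end{equation}
This formula is due to Dumitriu--Edelman \cite{DuE}. We use the form in Cantero--Simon
\cite[Theorem~7.1]{CS}, where it is derived from the fact that the eigenvalues and the
logarithms of the weights are conjugate variables for the Toda Poisson bracket.

\begin{theorem} \label{T7.1}
Let $d=1$, and assume \eqref{1.2} and \eqref{6.1}. Suppose that for some $C_0$ and all $n$, the
vector $(a_1,\dots,a_{n-1},b_1,\dots,b_n)$ has differential entropy at least $-C_0n$. Then $L>0$
almost everywhere with respect to $N$. Consequently, $N$ is absolutely continuous, and
\eqref{1.7}--\eqref{1.9} hold with $\calO=\bbR$.
\end{theorem}

\begin{remark}
The idea is that $\log\rho_j$ ranges over an interval of length about $2nL(x_j)$. By \eqref{7.1},
matrices with many eigenvalues where $L$ is small therefore occupy a very small volume.
\end{remark}

\begin{proof}
Suppose that $\{E\in(-K,K)\mid L(E)\le0\}$ has $N$-measure greater than $p$, for some $K$ and some
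$p>0$. Let $0<\gamma<1$. The constants $M,C_1,C_2,C_3$ below do not depend on $\gamma$. Since
$L(E+i\delta)\downarrow L(E)$, we can fix $\delta>0$ so that the open set
\[
U=\{E\in(-K,K)\mid L(E+i\delta)<\gamma\}
\]
has $N(U)>p$. For a suitable $M$, with probability tending to $1$,
\begin{equation} \label{7.2}
\#\{j\mid x_j\in U\}\ge pn \qquad \sum_jx_j^2\le Mn \qquad \sum_{s=1}^{n-1}\abs{\log a_s}\le Mn
\end{equation}

Write $P=P_{[1,n]}$. The residue of the corner entry of $(z-J_n)^{-1}$ at $x_j$ is
$\psi_j(1)\psi_j(n)=a_1\cdots a_{n-1}/P'(x_j)$. Therefore
\begin{equation} \label{7.3}
\log\frac1{\rho_j}\le2\log\abs{P'(x_j)}-2\sum_{s=1}^{n-1}\log a_s
\end{equation}
We always have $\log\abs{P'(x_j)}\le\sum_k\abs{x_j-x_k}$. For $x_j\in U$, we use instead
$\delta\abs{P'(x_j)}\le\abs{P(x_j+i\delta)}$ and \eqref{6.3}. Thus, with probability tending to $1$,
for all $j$,
\begin{equation} \label{7.4}
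\log\frac1{\rho_j}\le n\,\ell(x_j)\qquad\qquad
\ell(x)=\begin{cases}3\gamma & x\in U\\ C_1(1+\abs{x}) & x\notin U\end{cases}
\end{equation}
where $C_1\ge3$. Let $G$ be the set of $(a,b)\in(0,1]^{n-1}\times\bbR^n$ obeying \eqref{7.2} and
\eqref{7.4}.

We bound the Lebesgue measure of $G$ using \eqref{7.1} and $a_s\le1$. Fix $x$, and split the simplex
according to which weight $\rho_i$ is largest. There $\rho_i\ge1/n$, and we can use the other weights
as coordinates. So the $\rho$ integral is at most
\[
\sum_{i=1}^n n\prod_{j\ne i}n\,\ell(x_j)
\le\frac{n^{n+1}}{3\gamma}\prod_{j=1}^n\ell(x_j)
\le\frac{n^{n+1}}{3\gamma}\,\gamma^{pn}\bigl(C_1(1+\sqrt M)\bigr)^n
\]
In the last step we used \eqref{7.2} and the arithmetic-geometric mean inequality. The ordered $x$
with $\sum_jx_j^2\le Mn$ have volume at most $(2\pi eM)^{n/2}/n!$. Hence
\begin{equation} \label{7.5}
\abs{G}\le n\,\gamma^{-1}\,C_2^n\,\gamma^{pn}
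\end{equation}

Let $\bbQ$ make the $a_s$ uniform on $(0,1]$ and the $b_s$ standard Gaussian, all independent. Then
$\bbQ(G)\le\abs{G}$, and by hypothesis the law of $J_n$ has relative entropy at most $C_3n$ with respect
to $\bbQ$. Since $\bbP(G)\to1$, \eqref{2.2} and \eqref{7.5} give
\[
p\log(1/\gamma)\le\log C_2+C_3
\]
This is false for small $\gamma$. So $N(\{L\le0\})=0$, and almost surely the spectral projection of $H$
for this set vanishes.

Finally, $(a_1,\dots,a_{n-1})$ lies in the unit cube, so its entropy is at most $0$. By the chain
rule, \eqref{1.5} holds. Theorem~\ref{T6.1} now shows that $H$ is localized on $\bbR$, and
Theorem~\ref{T5.1} applies.
\end{proof}

\section{Application 3: Gaussian and Alloy-Type Potentials} \label{s8}

We return to general $d$, take $a\equiv1$, and verify \eqref{1.5} for the potentials \eqref{1.4}.
Let $\lambda>0$ and $\hat u(\xi)=\sum_su(s)e^{is\cdot\xi}$. We suppose that $\bbE\,\omega_0^2<\infty$, and
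that either $u\in\ell^1$, or else $u\in\ell^2$ and $\bbE\,\omega_0=0$. The following bound is a
standard consequence of the entropy power inequality.

\begin{proposition} \label{P8.1}
If $\omega_0$ has finite differential entropy $h_0$ and $\log\abs{\hat u}$ is integrable, then
\begin{equation} \label{8.1}
h\ge h_0+\int_{[0,2\pi]^d}\log\abs{\lambda\hat u(\xi)}\,\frac{d\xi}{(2\pi)^d}
\end{equation}
\end{proposition}

\begin{proof}
The inequality of Zamir--Feder \cite{ZF} says the following. If $A$ is a real $n\times k$ matrix of
rank $n$, and $\omega$ has $k$ independent entries of entropy $h_0$, then $A\omega$ has entropy at least
$nh_0+\frac12\log\det(AA^t)$.

Apply this to the part of $b_\Lambda$ that comes from the $\omega_t$ in a large cube. The remainder is
independent of that part, so adding it does not decrease the entropy. As the cube grows, $AA^t$
tends to the Toeplitz matrix $W$ on $\Lambda$ with symbol $\abs{\lambda\hat u}^2$, which is positive
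definite. Thus $h_\Lambda\ge nh_0+\frac12\log\det W$. Let $v_1,\dots,v_n$ be orthonormal eigenvectors of
$W$. Then $\sum_i\abs{\hat v_i}^2\equiv n$, so by Jensen's inequality,
\[
\log\det W=\sum_i\log\int\abs{\lambda\hat u}^2\abs{\hat v_i}^2\,\frac{d\xi}{(2\pi)^d}
\ge n\int\log\abs{\lambda\hat u}^2\,\frac{d\xi}{(2\pi)^d}
\qedhere
\]
\end{proof}

A centered stationary Gaussian field with spectral density $S$ has the form \eqref{1.4} with
$\hat u=\sqrt S$. So Theorems~\ref{T5.1} and \ref{T6.1} apply to it whenever $\log S$ is integrable,
however slowly its correlations decay.

For exponentially decaying $u$, localization at large disorder is known in every dimension. This
gives an unconditional statement.

\begin{theorem} \label{T8.2}
Let $u(0)\ne0$ and $\abs{u(s)}\le e^{-c\abs{s}}$ for some $c>0$. Let $\omega_0$ have a bounded density
supported in $[-\frac12,\frac12]$. Then for all large $\lambda$, the Schr\"odinger operator with
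potential \eqref{1.4} almost surely has simple spectrum, $N$ is absolutely continuous, and
\eqref{1.7}--\eqref{1.9} hold with $\calO=\bbR$.
\end{theorem}

\begin{remark}
Here $u$ may change sign and have infinite support, and $\hat u$ may vanish. In particular,
$\sum_su(s)=0$ is allowed. This case is excluded in \cite{TV,Klo12}.
\end{remark}

\begin{proof}
The function $\hat u$ is real analytic and not identically zero, so $\log\abs{\hat u}$ is integrable.
By Proposition~\ref{P8.1}, \eqref{1.5} holds. Kr\"uger \cite[Theorem~2.1]{Kru} proved that, under the
present hypotheses and for large $\lambda$, $H$ almost surely has pure point spectrum with
exponentially decaying eigenfunctions. Now apply Theorems~\ref{T4.2} and \ref{T5.1}.
\end{proof}

\section{Sharpness of the Entropy Condition} \label{s9}

We close by showing that Theorem~\ref{T5.1} fails if $h_\Lambda/\abs{\Lambda}$ is allowed to tend to
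$-\infty$, however slowly. The failure occurs already for $a\equiv0$. In that case $H$ is localized
on $\bbR$, and the eigenvalues of $H_\Lambda$ are the $b_s$ with $s\in\Lambda$.

\begin{theorem} \label{T9.1}
Let $c_m\to\infty$. There is a mixing stationary sequence $(b_s)_{s\in\bbZ}$, with $b_0$ uniform on
$[0,1]$ and $h_{\Lambda_m}\ge-c_m\abs{\Lambda_m}$ for all large $m$, for which \eqref{1.7} and \eqref{1.9}
are false when $a\equiv0$.
\end{theorem}

\begin{proof}
Let $j_1<j_2<\cdots$ be positive integers. For each $k$, let $(f_{k,s})_{s\in\bbZ}$ be a stationary
Markov chain on the set of functions from $\{0,1\}^{j_k-1}$ to $\{0,1\}$. At each step it is replaced
by a fresh uniformly random function with probability $4^{-j_k}$, and otherwise it is unchanged.
Take these chains to be independent.

Define $b_s\in[0,1]$ by its binary digits. The digit in position $j_k$ is $f_{k,s}$ applied to the
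preceding digits. All other digits are fair bits, independent of each other and of the chains.
Then $b_0$ is uniform, so $\nu=1$ on $[0,1]$. The sequence $b$ is a factor of a product of mixing
processes, so it is mixing.

To bound the entropy, reveal the digits of $b_\Lambda$ position by position, and within each position,
site by site. The digit of $b_s$ in position $j_k$ is conditionally a fair bit unless another site
of $\Lambda$ has the same preceding digits. Since $j_k-k$ of the preceding digits are independent fair
bits, this has probability at most $n2^{k-j_k}$. By \eqref{2.4} and the chain rule,
\[
h_\Lambda\ge-n\log2\,\sum_k\min(1,n2^{k-j_k})
\ge-n\bigl(1+\#\{k\mid2^{j_k}<4^kn\}\bigr)
\]
If the $j_k$ grow fast enough, this is at least $-c_mn$ for all large $m$.

Now take $m=5\cdot2^{j_k}$ and $\chi=1-1_{[0,5]}$. With probability tending to $1$ as $k\to\infty$,
$f_{k,s}$ is the same for all $s\in\Lambda_m$. Then at least half of the $2^{-j_k}$-cells in $[0,1)$
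contain no $b_s$ with $s\in\Lambda_m$. Since $5/n<2^{-j_k-1}$, we have $\Phi_m=1$ on the left half of each
of these cells. So $\int_0^1\Phi_m(E)\,dE\ge\frac14$, whereas the Poisson value is $e^{-5}$.
\end{proof}

\end{document}
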